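\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thrm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\tSpin}{\widetilde{\mathrm{Spin}}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\sU}{\mathsf{U}}

\title{A gap for orthogonal modular forms of half-integral weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

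\begin{document}

\begin{abstract}
We prove that a nonzero holomorphic modular form of half-integral weight on $\Or(l,2)$ has weight at least $l-13/2$, whatever its level and multiplier system, and that the weight $l-1/2$ occurs. Up to a bounded error, the least half-integral weight is therefore twice the singular weight. The proof rests on a Ramanujan bound for the nonlinear double covers of definite spin groups.
\end{abstract}

\maketitle

\section{Introduction}

Fix an even lattice $L$ of signature $(l,2)$ with $l\ge 5$. By a \emph{modular form} we mean a holomorphic modular form on the Type IV domain of $L$, for any finite-index subgroup of $\Or^+(L)$ and any multiplier system. The rational weights that occur lie in $\frac12\Z$ \cite{Hill}, and a nonconstant form has at least the \emph{singular weight} $l/2-1$. In integral weight this bound has the right size, because additive theta lifts \cite[\S 14]{Borcherds} give forms of weight $l/2+O(1)$. These lifts do not produce \emph{half-integral} weights $k\in\frac12+\Z$.

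Wang and Williams \cite{WW1} constructed holomorphic Borcherds products of half-integral weight for every $l$. Their starting point was the lack of singular-weight products for odd $l\geq 5$, and they remarked that their construction tends to give large weights. Singular-weight products are now known not to exist for $l>20$, $l\ne 26$ \cite{WW2}, and to be finite in number \cite{LW}; see also \cite{SWW}. These results concern the single weight $l/2-1$. As far as we know, no half-integral weight above it has been excluded in the literature.

We show that large weights are unavoidable, for Borcherds products and for all other modular forms.

\begin{thrm}\label{main}
Let $L$ be an even lattice of signature $(l,2)$ with $l\ge5$, and let $k\in\frac12+\Z$. \\
(i) If there is a nonzero modular form of weight $k$, then
$$k\ \ge\ 4\lfloor l/4\rfloor-7/2\ \ge\ l-13/2 .$$
(ii) If $k\ge l-1/2$, then there is a nonzero modular form of weight $k$.
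\end{thrm}

This leaves at most seven candidates for the least half-integral weight. We do not decide between them.

A form of half-integral weight is a genuine automorphic form on the nonlinear double cover $\tSpin$ of a spin group. If $k<l-1$, then it is not tempered at infinity. We deduce Theorem \ref{main} from the following bound towards the Ramanujan conjecture. The exponents $\nu_i$ are defined in Section 2; for the theta representation the largest one is $(m-1)/2$.

\begin{thrm}\label{ram}
Let $V$ be a positive-definite rational quadratic space with square determinant and dimension $2m$, where $m$ is even. Let $\pi$ be a genuine automorphic representation of $\tSpin(V)(\A)$. Let $p$ be an odd prime at which $V$ is split and $\pi_p$ has Iwahori-fixed vectors. Then the exponents of $\pi_p$ satisfy
$$|\nu_i|\le\theta/2<1/4,\qquad\text{where}\quad\theta=\frac12-\frac1{4m^2+1}.$$
If the last coordinate of the highest weight of $\pi_\infty$ is nonzero, then $\pi_p$ is tempered.
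\end{thrm}

To prove Theorem \ref{ram} we compare the trace formula of the cover with those of linear orthogonal groups along the map $\delta\mapsto\delta^2$. This requires a transfer factor, a fundamental lemma and a transfer of test functions. As in Shimura's correspondence \cite{Shimura}, the comparison doubles the infinitesimal character. No two entries of a doubled character differ by $1$, and this rules out every nontempered Arthur parameter. For Theorem \ref{main} we carry the bound to the finite places of $\Or(l,2)$ by restriction. An Eisenstein series on $\Or(l+2,4)$ then carries it to the real place.

Several of the ideas have precedents. Comparisons along power maps were made for $\GL_n$ by Flicker, Kazhdan and Patterson (see \cite{FK}, whose regular test functions we also use), and for real groups by Adams and Herb \cite{AH}. Li \cite{Li} reduced a fundamental lemma for $\mathrm{Mp}_{2n}$ to Ng\^o's theorem by descent. Bergeron and Clozel \cite{BC} used infinitesimal characters to restrict Arthur parameters. The restriction argument is that of Burger and Sarnak \cite{BS}, and the use of non-unitarity to exclude poles is due to Kim \cite{Kim}. We rely on Arthur's classification \cite{Arthur,Taibi}, whose last outstanding ingredients are supplied by \cite{AGIKMS,HD}.

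\section{Preliminaries}

We write $U$ for the hyperbolic plane and $\sn$ for the spinor norm. For an \'etale algebra $B$ over a local field $F$, let $(a,b)_B$ be the product of the quadratic Hilbert symbols of its factors. If $a\in F$ then $(a,b)_B=(a,\Nm b)_F$. The Hasse invariant of $\langle a_1,\dots,a_n\rangle$ is $\epsilon=\prod_{i<j}(a_i,a_j)_F$.

\subsection*{The double cover}
Embed all our quadratic spaces in a large sum $V^\sharp$ of hyperbolic planes. The quadratic Hilbert symbols define a double cover of $\Spin(V^\sharp\oplus U)(\A)$, and $\tSpin(V)$ is its restriction to $\Spin(V)$; see \cite{BD,GG}. The cover splits over the rational points. It also splits over small compact open subgroups and, at odd primes, over stabilizers of self-dual lattices $\Lambda$. We denote these local splittings by $s$ or $s_\Lambda$.

The Levi subgroup $\mathrm{GSpin}(V^\sharp)$ of $\Spin(V^\sharp\oplus U)$ has scalars given by the cocharacter $2e_0=(e_0+e_1)+(e_0-e_1)$, where $e_0$ belongs to $U$. In Steinberg's generators, $z(a)=\tilde h_{e_0+e_1}(a)\tilde h_{e_0-e_1}(a)$ is a central homomorphism lifting the scalars. It is compatible with the rational and integral splittings. For $\delta\in\SO(V)$, choose any lift $\tilde\delta$ to the cover of $\mathrm{GSpin}(V)$, with norm $a$, and put
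$$\delta^{[2]}=\tilde\delta^{\,2}z(a)^{-1}\in\tSpin(V).$$
This does not depend on the lift.

Let $\chi$ be a Hecke character of finite order. Pushing out along $\pm z(a)\mapsto\pm\chi(a)$ gives a central extension of $\SO(V^\sharp)(\A)$ by the circle group. We call its pullback under $g\mapsto g\oplus\det g\oplus1$ the group $\widetilde\Or(V)$. In it, $\delta^{[2]}$ is a lift of $\delta^2$. This lift commutes with conjugation and is rational when $\delta$ is rational. At odd primes where $\chi$ is unramified, it equals $s_\Lambda(\delta^2)$ whenever $\delta\Lambda=\Lambda$.

Let $\dim V$ be even. A maximal torus of $\SO(V)$ has the form $T=\{t\in E:t\bar t=1\}$, where $E$ is an \'etale algebra with involution and fixed algebra $B$. For $t=a/\bar a$ put $\beta(t)=a\bar a\in B^\times/B^{\times2}$. Then $\sn t=\Nm\beta(t)$, and $\beta(t)=2+t+t^{-1}$ if the right side is invertible.

\begin{lem}\label{cover}
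Let $F=\Q_v$. \\
(a) For $t,t'\in T(F)$ the commutator of their lifts is
$$[t,t']=(\beta(t),\beta(t'))_B\,(\sn t,\sn t')_F,$$
and $(tt')^{[2]}=[t,t']\,t^{[2]}t'^{[2]}$. \\
(b) Let $\iota_W$ be $-1$ on an even-dimensional subspace $W$ and $1$ on $W^\perp$. Then the scalar $\iota_W^{[2]}$ equals $a_v\,\epsilon(W)$, where $a_v$ depends only on $\dim W$ and $\det W$. For a rational space $W$ we have $\prod_va_v=1$. If $v$ is odd, $\chi_v$ is unramified and $\det W$ has even valuation, then $a_v=1$.
\end{lem}

\begin{proof}
(a) By Deligne \cite[\S3]{Deligne} (see also \cite[\S1]{Weissman}), the commutator on a maximal torus is the cup product of Kummer classes, paired by the standard bilinear form on cocharacters. The map $a\mapsto a/\bar a$ lifts to a homomorphism $E^\times\to\mathrm{GSpin}(V)$ with norm $\Nm a$. The cocharacters of $E^\times$ have a basis indexed by the homomorphisms $\sigma:E\to\bar F$, and the form pulls back to $1_{\sigma=\sigma'}-1_{\sigma=\bar\sigma'}+1$. So the commutator of $a/\bar a$ and $b/\bar b$ is $(a,b\bar b)_E(\Nm a,\Nm b)_F$, which is the first formula. The second follows from the definition.

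(b) Put $a_v(W)=\iota_W^{[2]}\epsilon(W)$. By Witt's theorem this depends only on the isometry class of $W$. Since $\sn\iota_W=\det W$, part (a) shows that it is multiplicative in orthogonal sums. For rational $W$ its product over all places is $1$.

Over $\R$, if $W$ is a definite plane, then $\iota_W^{[2]}$ is the endpoint of the lifted rotation of $W$ through $2\pi$. The rotations of a positive and of a negative plane together generate the fundamental group of $\Spin(V^\sharp\oplus U)(\R)$. Their endpoints therefore differ by $-1$, as do their Hasse invariants. This proves the claim for $v=\infty$.

For finite $v$, choose rational planes $W_1,W_1'$ of equal determinant that are non-isometric exactly at $v$ and $\infty$. The product formula gives $a_v(W_1)=a_v(W_1')$. If $W\not\cong W'$ have equal dimension and determinant, then $W\oplus W_1\cong W'\oplus W_1'$, so $a_v(W)=a_v(W')$. For the last assertion take a space $W$ with a self-dual lattice.
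\end{proof}

\subsection*{Conjugacy classes}
By a \emph{stable class} $\delta$ over $F$ we mean a monic polynomial over $F$ with roots $x_1,\dots,x_m$ such that the $x_i^2$ are distinct and different from $0$ and $4$. It defines algebras $B=F[x]$ and $E=B[\delta]$, where $\delta+\delta^{-1}=x$ and $\bar\delta=\delta^{-1}$. We always write
$$\gamma=\delta^2,\qquad y=\gamma+\gamma^{-1}=x^2-2,\qquad d=x^2-4 .$$
For $c\in B^\times/\Nm E^\times$, let $V_c$ be $E$ with the quadratic form $\tr_{B/F}(cu\bar u)$. Its determinant is $\Nm(-d)$. The $\Or(V)$-conjugacy classes in the stable class correspond to the $c$ with $V_c\cong V$, and their centralizer is $T$. We write $S(\delta,f)$ for the sum of the orbital integrals of $f$ over these classes.

\begin{lem}\label{trace}
(a) $\epsilon(V_{cc'})=\epsilon(V_c)\,(d,c')_B$. \\
(b) Let $X\in E^\times$ satisfy $\bar X=-X$. Suppose that $w=X^2$ generates $B$, with characteristic polynomial $Q$, and put $c=1/Q'(w)$. Then $V_c\cong(m-1)U\oplus\langle(-1)^{m-1},Q(0)\rangle$. Suppose also that $F=\Q_q$ with $q$ odd, that $w$ is topologically nilpotent, and that $\val Q(0)=2e$. Then $\Z_q[X]+\Z_q\,q^eX^{-1}$ is a self-dual lattice, on whose reduction $X$ is regular nilpotent.
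\end{lem}

\begin{proof}
Part (a) is \cite[Theorem 2.7]{Milnor}. For (b), Euler's formulas say that $\tr(w^i/Q'(w))$ is $-1/Q(0)$ for $i=-1$, is $0$ for $0\le i\le m-2$, and is $1$ for $i=m-1$. Hence the families $(w^i)_{0\le i<m}$, $(Xw^i)_{0\le i<m-1}$ and $(X^{-1})$ are mutually orthogonal. The first two have anti-triangular Gram matrices, with $1$ and $-1$ respectively on the antidiagonal. The vector $X^{-1}$ has value $1/Q(0)$. After scaling it by $q^e$ we have a basis of the lattice, and $X^{2m-2}\cdot1$ belongs to this basis.
\end{proof}

\subsection*{Exponents}
Let $p$ be odd, and suppose that $V\otimes\Q_p$ has a self-dual lattice. Let $I$ be an Iwahori subgroup, lifted by $s$, and let $\rho$ be half the sum of the positive roots. For a dominant cocharacter $n=(n_1,n_2,\dots)$ of $\SO(V)$ with even entries, put
$$t_n=n(p)^{[2]},\qquad \sU_n=p^{-\langle\rho,2n\rangle}\,[It_nI].$$
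We use the following standard facts \cite{Savin,GG,BJ}. The Hecke operators $\sU_n$ are invertible and satisfy $\sU_n\sU_{n'}=\sU_{n+n'}$. Let $\pi_p$ be irreducible and genuine with $\pi_p^I\ne0$. Then $\dim\pi_p^I$ is bounded independently of $\pi_p$, and the eigenvalues of $\sU_n$ on $\pi_p^I$ are those of $t_n$ on the normalized Jacquet module. So $\sU_n$ has spectral radius $p^{\langle\nu,2n\rangle}$, where $\nu=(\nu_1,\nu_2,\dots)$ is the dominant real parameter of $\pi_p$ in the Langlands classification. The $\nu_i$ are the \emph{exponents} of $\pi_p$. They satisfy $|\nu_i|\le\nu_1$.

\section{Proof of Theorem \ref{ram}}

The central group $z(\mu_2(\A))$ acts on $\pi$ by a character. Extend it to a Hecke character $\chi$ of finite order that is unramified at $p$, and form $\widetilde\Or(V)$. Fix a lattice $\Lambda\subset V$ and a large finite set $\Sigma$ of primes other than $p$. Let $K=\prod K_q$, where $K_p$ is the Iwahori subgroup of $\SO(V)(\Q_p)$, where $K_q$ is a small principal congruence subgroup for $q\in\Sigma$, and where $K_q=\Or(\Lambda_q)$ otherwise.

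An element of $\Or(V)(\Q)\cap\Spin(V)(\A)K$ has determinant one. Its spinor norm is positive and has even valuation everywhere, so the element comes from $\Spin(V)(\Q)$. Hence, for suitable $\Sigma$ and $K$, any given smooth $I$-fixed vector of $\pi$ extends to a genuine $K$-invariant function on $\Or(V)(\Q)\backslash\widetilde\Or(V)(\A)$ supported on $\Or(V)(\Q)\Spin(V)(\A)K$. The extension commutes with the $\sU_n$.

Let $\lambda$ be the highest weight of $\pi_\infty$, and let $\lambda'$ be its image under the outer automorphism. Fix even integers $n_1>\dots>n_m>0$. For $N\ge1$ we use the anti-genuine test function $f=\prod f_v$ in which
\begin{itemize}
\item $f_\infty$ is the sum of the characters of $\Spin(V)(\R)$ with highest weights $\lambda$ and $\lambda'$;
\item $f_p$ is the kernel of $\sU_{Nn}=\sU_n^N$;
\item for $q\ne p$, the function $f_q$ is supported over $K_q$ and is $1$ on $s(K_q)$.
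\end{itemize}
The trace of $f$ on genuine automorphic forms is a finite sum $\sum m_\alpha\alpha^N$ with $m_\alpha>0$. The numbers $\alpha$ include the eigenvalues of $\sU_n$ on $\pi_p^I$. It is therefore enough to prove that
\begin{equation}\label{goal}
\tr f=O\big(p^{\theta N|n|}\big),\qquad |n|=\textstyle\sum|n_i| ,
\end{equation}
with $0$ in place of $\theta$ if $\lambda_m\neq0$. Indeed this gives $\langle\nu,2n\rangle\le\theta|n|$, and we can let the direction of $n$ tend to $(1,0,\dots,0)$.

For a stable class $\delta$ over $F=\Q_v$, put $R=\prod_{i<j}(x_i+x_j)\in F$, and let $r\in B$ be the element with conjugates $\prod_{j\ne i}(x_i+x_j)$. Our transfer factor is $\omega(\delta)|R|$, where
$$\omega(\delta)=(x+2,r)_B\,(-1,R)_F .$$
For rational $\delta$ its product over all places is $1$. Put $f_v^\natural(\delta)=f_v(\delta^{[2]})$. We say that a function $f'_q\in C_c^\infty(\SO(mU)(\Q_q))$ \emph{matches} $f_q$ if
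$$S(\delta,f_q')=\omega(\delta)\,|R|\;S(\delta,f_q^\natural)\qquad\text{for all stable classes }\delta .$$
We prove \eqref{goal} in five steps. \\

Step 1. \emph{The transfer factor near an involution.} Let $v$ be finite, and let $\delta$ be a stable class of any degree whose eigenvalues are close to $\pm1$. For odd $v$, congruence modulo the maximal ideal is enough. Then $B=B^+\times B^-$ and $V_c=V_c^+\oplus V_c^-$. Let $b^\pm=\dim B^\pm$ and $D=\det V_c^-=\Nm_{B^-/F}(-d)$. Let $Q=Q_+Q_-$ be the characteristic polynomial of $w=(\gamma-\gamma^{-1})^2=y^2-4$. We claim that
\begin{equation}\label{near}
\omega(\delta)\,\epsilon(V_c^-)=C\cdot(d,\,cQ'(w))_{B^-},
\end{equation}
where the sign $C$ depends only on $b^+,b^-,D$, and $C=1$ if $v$ is odd and $\val D$ is even.

We compute modulo squares. On $B^+$ the element $x+2$ is a square. On $B^-$ put $u=\prod(x+x_i)$, where $x_i$ runs over the roots near $2$. There we have $x+2=-d$ and $r=(-1)^{b^--1}u$. Moreover $R=(-1)^{b^-(b^--1)/2}\Nm u$. Therefore
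$$\omega(\delta)=(d,u)_{B^-}\,(D,-1)_F^{\,b^--1}\,(-1,-1)_F^{\,b^-(b^--1)/2}.$$
Next, $w-w_i=(x+x_i)(x-x_i)(y+y_i)$ gives $Q_+(w)=(-1)^{b^+}u$ on $B^-$. Finally, Lemma \ref{trace} shows that $\epsilon(V_c^-)$ is $(d,cQ_-'(w))_{B^-}$ times a sign of the same kind as $C$. Since $Q'(w)=Q_+(w)Q_-'(w)$ on $B^-$, this proves \eqref{near}. \\

Step 2. \emph{The fundamental lemma.} We use the fundamental lemma for Lie algebras \cite{Ngo,W06} in the following form. Let $G$ be an unramified group over a local field of large residue characteristic. Let $X$ be an integral regular semisimple element of its Lie algebra, with centralizer $T$. Let $\kappa\in\widehat T$ be Galois-invariant, with unramified endoscopic group $H$. Then
\begin{equation}\label{ngo}
|D_G(X)|^{1/2}\,O^\kappa_X(1_{\mathfrak g(\cO)})=|D_H(X)|^{1/2}\,SO_X(1_{\mathfrak h(\cO)}).
\end{equation}
Here $D_G,D_H$ are the Weyl discriminants and hyperspecial subgroups have volume one. The weights $\kappa$ are normalized to be $1$ on the class of an integral element with regular reduction.

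\begin{prop}\label{FL}
For all sufficiently large primes $q$, the characteristic function of $\SO(\Lambda_q)$ matches $f_q$.
\end{prop}

\begin{proof}
Write $F=\Q_q$ and $\cO=\Z_q$. Both sides vanish unless the eigenvalues of $\delta$ are units, so we assume that they are. Consider the $T(F)$-orbits of pairs $(c,\Lambda)$, where now $\Lambda$ is any self-dual lattice in $V_c$ with $\gamma\Lambda=\Lambda$. All sums over pairs are weighted by the inverse volume of the stabilizer. With $\sigma(c,\Lambda)=\delta^{[2]}/s_\Lambda(\gamma)=\pm1$, we must show that
\begin{equation}\label{count}
\omega(\delta)\,|R|\sum_{(c,\Lambda)}\sigma(c,\Lambda)=\sum_{(c,\Lambda):\ \delta\Lambda=\Lambda}1 .
\end{equation}

Write $\delta=\delta_0\delta_1$, where $\delta_0$ has finite order prime to $q$ and $\delta_1$ is topologically unipotent. Define $\gamma_0,\gamma_1,x_0,y_0$ accordingly, and put $X=\gamma_1-\gamma_1^{-1}$. A lattice is stable under $\gamma$ if and only if it is stable under $\gamma_0$ and $X$. It is then stable under $\delta_1$. Since $\delta_1$ is a square in $T(F)$, we get $\sigma=\delta_0^{[2]}/s_\Lambda(\gamma_0)$.

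\emph{Reduction to one block.} The irreducible factors modulo $q$ of the characteristic polynomial of $y$ split $E$, and every pair $(c,\Lambda)$, into orthogonal blocks. In each block $y_0$ generates an unramified field $F_0$, with integers $\cO_0$. In a block with $y_0\ne2$, both $d$ and $x+2$ are units. Since $\det V$ is a square, the determinant of every block has even valuation. By Lemma \ref{cover}(a), $\sigma$ is the product of the signs of the blocks and of the Hilbert symbols of their spinor norms. These symbols do not depend on the pair.

In the block $y_0=2$ the element $\delta_0$ is an involution, so the sign of the block is $a_q\epsilon(V_c^-)$. Suppose that $D=\det V_c^-$ has odd valuation. Then no self-dual lattice is stable under $\delta$. Multiplying $c$ on this block by a non-square unit permutes the pairs, and it reverses $\epsilon(V_c^-)$ by Lemma \ref{trace}(a). So both sides of \eqref{count} vanish.

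Assume now that $\val D$ is even. Then the symbols of the spinor norms are trivial. For roots in different blocks, $x_i+x_j$ is a unit. Such factors can affect $\omega$ only on the part $B^-$ where $x\equiv-2$, and there they contribute the symbol of $\pm D$ with a unit, which is $1$. So both sides of \eqref{count} factor over the blocks, and we treat one block at a time. Let $G$ and $H$ be the connected centralizers of $\gamma_0$ and $\delta_0$ in it, as groups over $F_0$. Then $|D_G(X)/D_H(X)|^{1/2}=|R|$, and the right side of \eqref{count} is $SO_X(1_{\mathfrak h(\cO_0)})$.

\emph{The block $y_0=2$.} Here $G$ is special orthogonal and $H=\SO(V^+)\times\SO(V^-)$ is an unramified endoscopic group of $G$. By \eqref{near}, $\omega\sigma=(d,cQ'(w))_{B^-}$. This is the character $\kappa$ attached to $H$, and it is correctly normalized by Lemma \ref{trace}(b). So \eqref{count} is \eqref{ngo}.

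\emph{The blocks $y_0\ne2$.} The group $G$ is special orthogonal if $y_0=-2$, and is general linear or unitary otherwise. The lattice $\cO[\delta]$ is self-dual for a suitable $c$, so we may take $\delta\in G(\cO_0)$ as base point. The group $H$ is the centralizer of
$$J=\delta_0-\delta_0^{-1}=\delta_0(1-\gamma_0^{-1})\in\mathfrak g,\qquad J^2=y_0-2\in\cO_0^\times .$$
Put $\eta=1$ if $y_0-2$ is a square in $F_0$, and $\eta=-1$ otherwise. We first show that
\begin{equation}\label{omega}
\omega(\delta)=\eta^{\val R/[F_0:F]} .
\end{equation}
If $y_0=-2$, then $(x+2,r)_B=(2,R^2)_F=1$ and $\omega=(-1,R)_F$, which is \eqref{omega}. Otherwise $B$ is an algebra over the quadratic \'etale algebra $F_1=F_0[x_0]$ defined by $x_0^2=y_0+2$. Let $R_0\in F_0$ be the product of the $x_i+x_j$ with $x_i\equiv x_0$ and $x_j\equiv-x_0$. Up to units, $\Nm_{B/F_1}r=R_0$ and $\Nm_{F_0/F}R_0=R$. Hence
$$\omega=(x_0+2,R_0)_{F_1}(-1,R_0)_{F_0}=(y_0-2,R_0)_{F_0},$$
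which is again \eqref{omega}.

Let $G_{sc}$ be the simply connected cover of the derived group of $G$, and let $H'$ be the preimage of $H$ in it. Replacing $(G,H)$ by $(G_{sc},H')$ multiplies both orbital integrals by the same constant. We may fix $\Lambda$ and $\gamma_0$ and regard $\sigma$ as a function on the stable $G$-orbit of $J$. Conjugating $J$ by $g\in G(F_0)$ multiplies $\sigma$ by $[g,\gamma_0]$. Since $G_{sc}(F_0)$ is perfect, $\sigma$ is constant on its orbits, and $\sigma=1$ on the orbit of the base point. If $\eta=1$, then $H$ is a Levi subgroup. In that case, and also if $H=G$, there is only one orbit and $\omega=1$. Then \eqref{count} is the descent formula for orbital integrals.

Suppose that $\eta=-1$ and $H\ne G$. Let $\ell$ be the $\cO_0$-length of $(\Lambda+J\Lambda)/\Lambda$. We claim that $\sigma$ takes both values and that
\begin{equation}\label{sigma}
\sigma=(-1)^{\ell/2}.
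\end{equation}

\emph{$G$ unitary.} Here $\delta_0=\mu\iota$, where $\mu$ is a scalar of norm one and $\iota$ is an involution with $(-1)$-eigenspace $V^-$. Lemma \ref{cover} gives $[\mu,\iota]=1$ and $\sigma=\epsilon(V^-)$. By Lemma \ref{trace}(a) this is the parity of the valuation of the hermitian determinant of $V^-$, and both parities occur. The discriminant module of $\Lambda\cap V^-$ is $(\Lambda+\iota\Lambda)/\Lambda$, which has length $\ell/2$ over $\cO_0[\gamma_0]$.

\emph{$G=\GL(W)$.} Here $\Lambda=\Lambda_W\oplus\Lambda_W^*$, and $J$ is the conjugate of the base point by some $g\in\GL(W)$. By Lemma \ref{cover}(a), $\sigma=(\det g,y_0+2)_{F_0}=(-1)^{\val\det g}$. The lattices $g\Lambda_W$ and $\Lambda_W+J\Lambda_W$ are modules over the unramified quadratic ring $\cO_0[J]$, so their relative length is even. The second contains $\Lambda_W$ with colength $\ell/2$.

\emph{$G$ orthogonal.} The Hasse invariant determines the hermitian space defined by $J$, so again $J$ is the conjugate of the base point by some $g\in G(F)$. By Lemma \ref{cover}(a), $\sigma=(\sn g,-1)_F=(-1)^{\val\sn g}$. By the Cartan decomposition this is the parity of the length of $\Lambda/(\Lambda\cap g\Lambda)$. We may take for $g\Lambda$ any $J$-stable self-dual lattice. Now $\langle u,Ju'\rangle$ is a nondegenerate alternating form on $\Lambda/(\Lambda\cap J\Lambda)$ with values in $F/\cO$. Let $\Lambda_1\subset\Lambda$ be the preimage of a Lagrangian submodule. Then $\Lambda_1+J\Lambda_1$ is $J$-stable and self-dual. It meets $\Lambda$ in $\Lambda_1$, which has colength $\ell/2$. This proves the claim.

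The abelianization of $H'$ is a one-dimensional anisotropic torus, whose character group is generated by a minuscule weight $\varpi$. So the $G_{sc}(F_0)$-orbits in the stable orbit of $J$ are parametrized by $H^1(F_0,H')=\{\pm1\}$. Since $\sigma$ takes both values, on the stable class of $X$ it is the homomorphism $H^1(F_0,T_{sc})\to H^1(F_0,H')$. By Tate--Nakayama duality this is given by $\kappa=\varpi(-1)\in\widehat{T_{sc}}$. The coroots that are trivial on $\kappa$ are exactly those of $H'$. Thus $H'$ is the endoscopic group of $\kappa$.

To deduce \eqref{count} from \eqref{ngo}, it remains to check that $\omega\sigma=1$ for one pair on which $X$ has regular reduction. If $y_0\ne-2$ we take $\Lambda=\cO[\gamma]$, which is self-dual for a suitable $c$. If $y_0=-2$ we take the lattice $\cO[\gamma]+\cO\,\Nm(x)X^{-1}$ of Lemma \ref{trace}(b). In both cases $\cO[\gamma]\subset\Lambda\subset\cO[\delta]$, and the first inclusion has colength $\val\Nm(x)$. In terms of the unit $j=\delta-\delta^{-1}$,
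$$\cO[\delta]=\cO[x]\oplus j\,\cO[x],\qquad\cO[\gamma]=\cO[y]\oplus xj\,\cO[y].$$
Comparing discriminants shows that $\cO[x]/\cO[y]$ has length $\val R$. So $\Lambda$ has colength $2\val R$ in $\cO[\delta]=\Lambda+J\Lambda$. Hence $\ell/2=\val R/[F_0:F]$, and \eqref{omega} and \eqref{sigma} give $\omega\sigma=1$.
\end{proof}

Step 3. \emph{The remaining places.} Let $q\in\Sigma$. If $\gamma\in K_q$, then $\delta=\iota u$, where $u$ is the square root of $\gamma$ near $1$ and $\iota$ is an involution. As $K_q$ is small, $u^{[2]}=s(\gamma)$ and $[\iota,u]=1$. So $f_q^\natural(\delta)=a_q^{-1}\epsilon(V_c^-)1_{K_q}(\gamma)$.

Fix one of the finitely many types $(b^-,D)$. Write $mU=W^+\oplus W^-$ with $W^-$ of this type and with $H=\SO(W^+)\times\SO(W^-)$ quasi-split. This is an endoscopic group of $\SO(V)$ over $\Q_q$. By \cite[\S1.10]{W10}, its Langlands--Shelstad transfer factor near the identity is a constant times $(d,cQ'(w))_{B^-}|R|$. By \eqref{near} and the transfer theorem \cite{W97,Ngo}, the function $\omega(\delta)|R|\,S(\delta,f_q^\natural)$ is therefore, for $\delta$ of this type, the stable orbital integral at $u^2$ of a test function on $H$ supported near $1$. Pull this test function back under $u\mapsto u^2$. Now $H$ is the connected centralizer of $\iota_{W^-}$. So Harish-Chandra descent gives a test function on $\SO(mU)$, supported near the class of $\iota_{W^-}$, with these stable orbital integrals at $\iota_{W^-}u$. The sum over all types matches $f_q$.

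At $p$ we use $u_n=p^{-\langle\rho,n\rangle}\mathrm{vol}(I)^{-1}1_{In(p)I}$. Let $T_0$ be the diagonal torus. Since $n$ is regular, every element of $In(p)I$ is $I$-conjugate to an element of $n(p)T_0(\Z_p)$, and there the orbital integral of $u_n$ is $p^{-\langle\rho,n\rangle}/\mathrm{vol}\,T_0(\Z_p)$. The same holds for $\sU_n$, with $2n$ in place of $n$. Let $\delta\in n(p)T_0(\Z_p)$. Because the $n_i$ are even and distinct, we have $\delta^{[2]}\in t_n\,s(T_0(\Z_p))$ and $\omega(\delta)=1$, while $|R|=p^{\langle\rho,n\rangle}$. Applying this to $Nn$ shows that $u_{Nn}$ matches $f_p$.

At infinity only classes with all $x_i\in(-2,2)$ occur. For them $x+2>0$, so $\omega(\delta)|R|=R$. The Weyl denominator is $\prod_{i<j}(x_i-x_j)$, and $R$ is the quotient of its values at $\delta^2$ and at $\delta$. Weyl's character formula gives
$$\omega(\delta)|R|\,f_\infty^\natural(\delta)=\tr\xi(\delta)+\tr\xi'(\delta).$$
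Here $\xi,\xi'$ are the algebraic representations of $\SO_{2m}$ with infinitesimal characters $2(\lambda+\rho)$ and $2(\lambda'+\rho)$. \\

Step 4. \emph{The trace formula.} The quotient $\Or(V)(\Q)\backslash\Or(V)(\A)$ is compact. So $\tr f$ is the sum, over the rational conjugacy classes $\gamma$, of
$$\int_{T(\Q)\backslash\Or(V)(\A)}f(g^{-1}\gamma g)\,dg .$$
Because of $f_p$, only elements $\gamma\in\SO(V)$ with distinct eigenvalues occur. The algebra $E=\Q[\gamma]$ is a product of CM fields, say $e$ of them.

The integral vanishes unless $[\gamma,t]=1$ for all $t\in T(\A)$. By Lemma \ref{cover}(a) this says that the quadratic character of $\A_B^\times$ attached to $(2+y)\Nm(2+y)$ is trivial on the norms from $E$. This element is totally positive and $E$ is CM, so by class field theory it is a square. Taking norms and using that $m$ is even, we find that $\Nm(2+y)$ is a square. Hence $2+y=x^2$ with $x\in B$, and $\gamma$ is the square of $\delta=(1+\gamma)/x\in T(\Q)$. The square roots of $\gamma$ are the $2^e$ elements $\delta\iota$ with $\iota\in T(\Q)$, $\iota^2=1$, and they lie in distinct stable classes. Therefore
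$$\tr f=\sum_\delta2^{-e}\,\mathrm{vol}(T(\Q)\backslash T(\A))\sum_{c\in B^\times/\Nm E^\times}\ \prod_vO_v(\delta,c).$$
Here $\delta$ runs over the rational stable classes. The factor $O_v(\delta,c)$ is the orbital integral of $f_v^\natural$, and is zero if $V_c\not\cong V$ over $\Q_v$.

Each $\iota$ defines a factor $B^-$ of $B$ and a character $\kappa_\iota(c)=\prod_v(d,c_v)_{B^-\otimes\Q_v}$ of $\A_B^\times/\Nm\A_E^\times$. By class field theory $B^\times/\Nm E^\times$ is the common kernel of these characters. Lemmas \ref{cover} and \ref{trace}(a) and Hilbert reciprocity give, for adelic $c$,
$$\prod_vO_v(\delta\iota,c_v)=\kappa_\iota(c)\prod_vO_v(\delta,c_v).$$
So the sum over $c$ equals $2^{-e}\sum_\iota\prod_vS(\delta\iota,f_v^\natural)$. The average over $\iota$ is absorbed by the sum over $\delta$. Now Steps 2 and 3 and the product formula for $\omega|R|$ give
\begin{equation}\label{stable}
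\tr f=\mathrm{const}\cdot\sum_\delta2^{-e}\,v(T)\,\big(\tr\xi(\delta)+\tr\xi'(\delta)\big)\prod_{q<\infty}S(\delta,f_q').
\end{equation}
Here $v(T)=\mathrm{vol}(T(\Q)\backslash T(\A_{\mathrm{fin}}))$, the sum is over the classes with $T(\R)$ compact, and the constant does not depend on $N$.

Average each $f_q'$ with its conjugate by a reflection, and put $f'=\prod f_q'$. This does not change \eqref{stable}. It replaces $u_{Nn}$ by its average with $u_{Nn'}$, where $n'=(n_1,\dots,n_{m-1},-n_m)$. Any family $(c_q)_{q<\infty}$ comes from exactly $2^{m-e}$ rational $c$, because the $m$ real signs of $c$ are subject to one condition for each factor of $B$. Consequently
\begin{equation}\label{compare}
\tr f=\mathrm{const}\cdot\sum_W\big(\Ell_{\SO(W)}(\xi,f')+\Ell_{\SO(W)}(\xi',f')\big).
\end{equation}
Here $W$ runs over the finitely many rational spaces of dimension $2m$ that are split at every prime, and
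$$\Ell_M(\xi,f')=\sum_{\delta}v(T)\,\tr\xi(\delta)\,O_\delta(f')$$
is the sum over the $\R$-elliptic conjugacy classes of $M(\Q)$. \\

Step 5. \emph{The linear side.} Consider the products $M$ of groups $\GL_1$, groups $\GL_2$ and at most one group $\SO(W)$, where $W$ is even-dimensional, is split at every prime and has even signature indices. Let $Z_M$ be the identity component of the real points of the split center. Call an irreducible finite-dimensional representation of $M(\R)/Z_M$ \emph{spread} if, on each factor, the eigenvalues of its infinitesimal character in the standard representation differ by even integers. The representations $\xi$ and $\xi'$ are spread, since the numbers $\pm2(\lambda+\rho)_i$ all have the same parity. For a cocharacter $n$ whose entries have distinct nonzero absolute values, define $u_n$ on $M(\Q_p)$ using the chamber that contains $n$.

\begin{prop}\label{ell}
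Let $\xi$ be spread and let $h$ be a test function at the finite places other than $p$. Then $\Ell_M(\xi,hu_{Nn})=O(p^{\theta N|n|})$.
\end{prop}

\begin{proof}
We use induction on $\dim M$. Only strongly regular elements meet the support of $f'=hu_{Nn}$. So Arthur's Lefschetz formula \cite[Theorem 6.1]{A89} reads
$$\sum_\Pi a(\Pi)\tr\Pi_{\mathrm{fin}}(f')=\Ell_M(\xi,f')+\sum_{M'\ne M}c_{M'}\sum_{\delta}v(T)\,\Phi_{M'}(\delta,\xi)\,O_\delta(f'_{M'}).$$
On the left is a fixed finite linear combination of discrete automorphic representations $\Pi$ whose infinitesimal character is that of the dual of $\xi$. On the right, $M'$ runs over the Levi subgroups with $\R$-elliptic tori, which are again groups of our kind. The element $\delta$ runs over the $\R$-elliptic classes of $M'(\Q)$, and $f'_{M'}$ is the constant term. The function $\Phi_{M'}$ is $\pm|D_M/D_{M'}|^{1/2}$ times the stable discrete series character attached to $\xi$.

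By \cite[Theorem 1.5.2]{Arthur} and \cite{Taibi}, the orthogonal factor of $\Pi$ lies in the packet of a parameter $\boxplus\,\Pi_i[d_i]$ with the same infinitesimal character. The $\Pi_i$ are unitary cuspidal representations of general linear groups. If some $d_i$ exceeded $1$, two eigenvalues of this character would differ by $1$. So all $d_i$ are $1$. For the same reason the $\GL_2$ factors of $\Pi$ are cuspidal. At every place, a unitary cuspidal representation of $\GL_a$ has exponents at most $\frac12-\frac1{a^2+1}$ \cite{MS}. Thus $\Pi_p$ is a constituent of a representation induced from a tempered one twisted by exponents of size at most $\theta$. It follows that the left side is $O(p^{\theta N|n|})$.

Now fix $M'\neq M$. The constant term of $u_{Nn}$ has the same orbital integrals as a sum of functions $u_{Nn''}$ on $M'$, with $n''$ Weyl conjugate to $n$. Cut $h_{M'}$ into finitely many pieces, on each of which the rational characters of $M'$ have constant absolute values at all primes other than $p$. For one piece and one $n''$, the product formula fixes their real absolute values too. So $\delta$ lies, up to conjugacy, in boundedly many cosets of the maximal connected compact subgroup of the elliptic torus. Sign characters of the $\GL_1$ factors separate these cosets.

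The real roots are constant on each coset. By Harish-Chandra's character formula, $\Phi_{M'}$ is therefore a linear combination there of characters of finite-dimensional representations of $M'(\R)/Z_{M'}$. Up to central twists, their infinitesimal characters are Weyl conjugates of that of $\xi$. So they lie in a fixed finite set of spread representations. The coefficients are bounded independently of $N$, because $|D_M|^{1/2}$ times a discrete series character is bounded. The induction hypothesis now bounds the term for $M'$.
\end{proof}

Together with \eqref{compare} this proves \eqref{goal}. If $\lambda_m\ne0$, then the numbers $\pm2(\lambda+\rho)_i$ are distinct. All the cuspidal representations in the last proof are then, up to twist, regular algebraic and essentially self-dual. Such representations are tempered \cite{Caraiani}, so $\theta$ can be replaced by $0$. \qed

\section{Proof of Theorem \ref{main}}

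For a rational quadratic space $V_1$, let $P$ be the stabilizer in $\Spin(V_1\oplus2U)$ of an isotropic plane of $2U$. Its Levi subgroup $M$ is isogenous to $\GL_2\times\SO(V_1)$ and has derived group $\SL_2\times\Spin(V_1)$. Let $\tau$ be a genuine cuspidal representation of $\widetilde M(\A)$ that is trivial on $Z_M$. Write $I(\tau,s)$ for the representation unitarily induced from $\tau\otimes|\det|^s$, and $A(s)=\bigotimes A_v(s)$ for the standard intertwining operator attached to the nontrivial Weyl element $w$.

We use two facts from \cite[IV.3.11, V.3.13]{MW}, which includes covering groups. First, in $\operatorname{Re}s>0$ the operator $A(s)$ and the Eisenstein series have the same poles. These are real and simple, and there are none unless $w\tau\cong\tau$. Second, the residues are square-integrable and span the discrete spectrum with cuspidal support on $M$.

Put $V=L\otimes\Q$. Since $l\ge5$, we have $V=V_+\oplus2U$ with $V_+$ positive-definite. Take $V_1=V_+$ for the moment, and use the corresponding tube domain coordinates $(z_1,\mathfrak z,z_2)$. A holomorphic function of $z_1$ alone, lifted to the group in weight $k$, transforms under $Z_M$ by $|\det|^{k/2}$. The modulus character of $P$ is $|\det|^{l-1}$. Let $D_k$ be the holomorphic discrete series of $\widetilde\SL_2(\R)$ of weight $k>1$, with $\Spin(V_+)(\R)$ acting trivially. It follows that
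\begin{equation}\label{embed}
I(D_k,-s_0)\ \text{ contains a holomorphic vector of weight $k$, where }\ s_0=\frac{l-1-k}2 .
\end{equation}
For $k>l/2-1$, any holomorphic vector of weight $k$ generates one and the same irreducible module $\pi_k$ \cite{Wallach}. If also $s_0>0$, then $\pi_k$ is the Langlands quotient of $I(D_k,s_0)$. \\

(i): We proceed in four steps. Call a rational space $V_1$ \emph{good} if it has a subspace $V_0$ of codimension two that satisfies the hypotheses of Theorem \ref{ram}. \\

Step 1. \emph{Let $V_1$ be good and $G=\Spin(V_1)$. For almost all $p$, every genuine irreducible representation of $\widetilde G(\Q_p)$ with Iwahori-fixed vectors that embeds in $L^2(G(\Q)\backslash\widetilde G(\A))$ has $\nu_1\le1+\theta/2<5/4$.}

Let $H=\Spin(V_0)$ and $\dim V_0=2m$. Choose Iwahori subgroups $I_H\subset I_G$ at $p$. Put $n=(2,0,\dots,0)$ and $t=t_n\in\widetilde H(\Q_p)$. The genuine $I_H$-fixed vectors in $L^2(H(\Q)\backslash\widetilde H(\A))$ form an orthogonal sum of $\sU_n$-stable spaces of bounded dimension. On each of them $\sU_n$ has bounded norm, and it has spectral radius at most $p^{2\theta}$ by Theorem \ref{ram}. Putting $\sU_n$ in triangular form gives a constant $C$ such that, for all such vectors $\varphi$ and all $N\geq1$,
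\begin{equation}\label{decay}
|\langle t^N\varphi,\varphi\rangle|\le CN^C\,p^{N(2\theta-4(m-1))}\,\|\varphi\|^2 .
\end{equation}

The same bound holds on $G$. By density it is enough to check it for a genuine continuous $\varphi$ of compact support that is fixed by $I_G$ and by an open subgroup at the other primes. Take a large prime $q\ne p$, and let $\mathsf T_j$ be the averages over a sequence of spherical double cosets going to infinity in $G(\Q_q)$. Let $\Phi$ be $(t^N\varphi)\bar\varphi$ or $|\varphi|^2$. By strong approximation and the Howe--Moore theorem, $\mathsf T_j\Phi$ tends in $L^2$ to the mean of $\Phi$. The convergence is locally uniform because the $\mathsf T_j\Phi$ are equicontinuous. For $g\in\widetilde G(\Q_q)$, apply \eqref{decay} to the function $h\mapsto\varphi(hg)$ on the compact space $H(\Q)\backslash\widetilde H(\A)$. Averaging over $g$ in the $j$-th double coset and letting $j\to\infty$ gives \eqref{decay} on $G$.

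Now take for $\varphi$ an eigenvector of the operator $\sU_n$ of $G$ whose eigenvalue has absolute value $p^{4\nu_1}$. The first entry of $\rho$ for $G$ is $m$, so the left side of \eqref{decay} is $p^{N(4\nu_1-4m)}\|\varphi\|^2$. Hence $\nu_1\le1+\theta/2$. \\

Step 2. \emph{Let $V_1$ be good, and suppose that $\widetilde\SL_2(\R)$ acts on $\tau_\infty$ through discrete series of weight at least $5/2$. Then neither $A(s)$ nor $A_\infty(s)$ has a pole at a real point $s\ge7/4$.}

Restrict a form in $\tau$ that is nonzero at $1$ to the derived group of $\widetilde M$. For almost all $p$, Step 1 shows that the exponents of $\tau_p$ on $\Spin(V_1)$ are at most $\nu_*=1+\theta/2$. Its exponent on $\SL_2$ is zero, by Shimura's correspondence \cite{Shimura} and Deligne's bound.

Embed $\tau_p$ in an unramified principal series. Then $A_p(s)$ is a product of rank one operators, one for each relative root $\alpha$ in the unipotent radical of $P$. Each belongs to a group $\widetilde\SL_2$ over a field with $q_\alpha=p$ or $p^2$ residue classes. By the Gindikin--Karpelevich formula \cite{McNamara}, it multiplies the spherical vector by
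$$c(z_\alpha)=\frac{1-q_\alpha^{-1}z_\alpha}{1-z_\alpha},$$
where $z_\alpha$ is the value of the inducing character on a lift of $\alpha^\vee(p)^2$. Its composite with the reverse operator is $c(z_\alpha)c(z_\alpha^{-1})$. We have $|z_\alpha|\le p^{-2(\operatorname{Re}s-\nu_*)}$ for all $\alpha$, and $|z_\alpha|=p^{-4\operatorname{Re}s}$ if $q_\alpha=p^2$.

Since $7/4>\nu_*+1/2$, there are two consequences for $s\ge7/4$. First, the product of the $c(z_\alpha)$ over all $\alpha$ and almost all $p$ is holomorphic and nonzero near $s$. Second, $A_p(s)$ is injective. Its image is the Langlands quotient because $s>\nu_*$, so $I(\tau_p,s)$ is irreducible.

Suppose that $A(s)$ has a pole at $s_1\ge7/4$. Then $w\tau\cong\tau$, and the residues of the Eisenstein series show that $I(\tau_p,s_1)$ is unitary. For every $s\ge s_1$ the operator $A_p(s)$ defines a nondegenerate invariant sesquilinear form on $I(\tau_p,s)$. Normalized to be $1$ on the spherical vector, it is hermitian and continuous in $s$. It is definite at $s_1$, hence for all $s\ge s_1$. This is impossible, since the exponents of unitary representations are bounded. So $A(s)$ has no such pole.

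At each of the remaining finite places, a section supported on the big cell shows that $A_q(s)$ does not vanish at $s_1$. By the first consequence above, a pole of $A_\infty(s)$ at $s_1$ would then be a pole of $A(s)$. \\

Step 3. \emph{Reduction to cusp forms.} Suppose that $\Psi\ne0$ has half-integral weight $k\le4\lfloor l/4\rfloor-9/2$. Rational subspaces are dense, so $\Psi$ has a nonzero restriction to the domain of some rational subspace of signature $(4\lfloor l/4\rfloor,2)$. We may therefore assume that $4$ divides $l$ and that $k\le l-9/2$. Then
$$l\ge8,\qquad k>l/2-1\ge3,\qquad s_0\ge7/4 .$$
By the Hasse--Minkowski theorem, $V$ contains the plane $\langle-1,-\det V\rangle$ and $V_+$ contains the plane $\langle1,\det V_+\rangle$. Their complements show that $V$ and $V_+$ are good.

The automorphy factor of weight $k$ lives on $\tSpin(V)(\R)$ and is genuine. On a small congruence subgroup of $\Spin(V)(\Q)$, the adelic cover supplies one multiplier system of weight $k$. That of $\Psi$ differs from it by a character. This character has finite order by property (T), and it has a congruence kernel by the congruence subgroup property \cite{Kneser}. So $\Psi$ defines a genuine automorphic form on $\tSpin(V)(\A)$, which generates $\pi_k$ at infinity.

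Consider its constant term along the stabilizer of an isotropic line, and put $G_1=\Spin(V_+\oplus U)$. Classically this term is a constant on the tube domain. So it is left invariant under $G_1(\Q)$ and under the lift of the simply connected group $G_1(\R)$. By strong approximation, these generate a closed subgroup of $\widetilde G_1(\A)$ that maps onto $G_1(\A)$. It contains the kernel $\pm1$, because the cover does not split over a root subgroup $\SL_2(\Q_p)$. As $\Psi$ is genuine, this constant term is zero.

The constant term along $P$, for $V_1=V_+$, is therefore cuspidal. Classically it is a function of $z_1$, so it lies in a sum of spaces $I(\tau,-s_0)$ with $\tau_\infty=D_k$. Since $s_0>0$, Langlands' criterion \cite[I.4.11]{MW} shows that $\Psi$ is square-integrable. If this constant term were nonzero, then the non-cuspidal part of $\Psi$ would be a nonzero sum of residues at $s_0$ of Eisenstein series attached to such $\tau$. Step 2 excludes this. So $\Psi$ is a cusp form. \\

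Step 4. \emph{A pole at the real place.} Now take $V_1=V$, so that the large group has signature $(l+2,4)$. The product of $\Psi$ with the $2k$-th power of Dedekind's eta function is a cusp form on the derived group of $\widetilde M$. At a small enough level it extends by zero to a cusp form on $\widetilde M(\A)/Z_M$. Hence there is a cuspidal $\tau$ such that the restriction of $\tau_\infty$ to the derived group contains $D_k\otimes\pi_k$.

Let $M_0\subset M$ be the Levi subgroup isogenous to $\GL_2\times\GL_2\times\SO(V_+)$. By \eqref{embed}, $\tau_\infty$ is the Langlands quotient attached to the exponent $(0,s_0)$ and to a discrete series representation $\zeta$ of $\widetilde M_0(\R)$. On both $\SL_2$ factors $\zeta$ has the infinitesimal character of $D_k$.

The reduced roots of $M_0$ are proportional to $\pm s$, $\pm s'$ and $\pm s\pm s'$ in the coordinates $(s,s')$. Let $P_1$ and $P_2$ be the parabolic subgroups with Levi subgroup $M_0$ for the chambers $s>s'>0$ and $s'>s>0$. The standard intertwining operators for $\zeta$ satisfy
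$$J_{\bar P_1|P_1}(s,s_0)=J_{\bar P_1|P_2}(s,s_0)\circ J_{P_2|P_1}(s,s_0).$$
The operator $J_{\bar P_1|P_2}$ involves only the roots $s$, $s'$ and $s+s'$, which are positive at $(s_0,s_0)$. Near that point it is given by a convergent integral, and it is nonzero.

The operator $J_{P_2|P_1}$ is induced from the Levi subgroup of type $\GL_4\times\SO(V_+)$. In that group the elliptic torus of $M_0$ is fundamental. Harish-Chandra's formula \cite[\S24]{HC}, which holds for finite covers, then says that the Plancherel density is a constant times the product of the roots in the unipotent radical, evaluated at the infinitesimal character. On $\GL_4$ this character is $(s\pm\frac{k-1}2,\,s_0\pm\frac{k-1}2)$. So the density is a constant times
$$(s-s_0)^2\big((s-s_0)^2-(k-1)^2\big).$$
For imaginary $s-s_0$, the reciprocal of the density is $J^*J$, where $J$ is the operator on this Levi subgroup. Hence $J_{P_2|P_1}$ has a simple pole at $s=s_0$ with invertible residue. It follows that $J_{\bar P_1|P_1}(s,s_0)$ has a pole there.

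On the other hand, $J_{\bar P_1|P_1}(s,s_0)$ is, up to a Weyl translation, the composite of the projection onto $I(\tau_\infty,s)$, the operator $A_\infty(s)$, and an inclusion. In the compact picture the first and last maps do not depend on $s$. So $A_\infty(s)$ has a pole at $s_0\ge7/4$. This contradicts Step 2 and proves (i). \\

(ii): Let $k\ge l-1/2$ and $V_1=V_+$. At a small enough level there is a nonzero genuine automorphic form on $\tSpin(V_+)(\A)$ that is fixed by $\Spin(V_+)(\R)$. As in Step 4, its product with a power of the eta function yields a cuspidal $\tau$ with $\tau_\infty=D_k$. The element $w$ inverts the split center of $M$. So after twisting by $\psi\circ\det$, for a Dirichlet character $\psi$ of large order, $\tau$ and $w\tau$ have different central characters.

The Eisenstein series is then holomorphic at $s=-s_0>0$, and it defines an equivariant map from $I(\tau,-s_0)$ to automorphic forms. This map is injective, because the two summands of the constant term have different exponents. The image of a vector whose real component is the holomorphic vector in \eqref{embed} gives a nonzero modular form of weight $k$. \qed

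\section{Examples}

We close with two illustrations of the gap.

\begin{ex}
For $l=26$, Borcherds' form $\Phi_{12}$ has weight $12$, whereas the least half-integral weight lies between $41/2$ and $51/2$ for every lattice. For odd $l\ge13$, the singular weight is excluded together with every half-integral weight below $l-13/2$.

The theorem also constrains divisors in integral weight. The Type IV domain is simply connected, so a form whose zeros all have even order has a holomorphic square root. Hence every nonzero modular form of odd weight less than $2l-13$ vanishes to odd order along some divisor.
\end{ex}

\begin{ex}
Take $L=K\oplus2U$, where $K$ has rank $N\ge3$ and Gram matrix $\mathrm{diag}(8,\dots,8)$. Wang and Williams \cite{WW1} construct a meromorphic Borcherds product $\Psi_N$ of weight $1/2$ for $L$, and obtain holomorphic products by writing it as a quotient. Suppose that $\Psi_N=\Psi'/\Psi''$ with modular forms $\Psi'$ and $\Psi''$ of weights in $\frac12\Z$, which need not be products. One of the two has half-integral weight, so both have weight at least $N-5$.
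\end{ex}

\end{document}
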